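\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,mathrsfs,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\A}{\mathscr A}
\newcommand{\sfd}{{\sf d}}
\newcommand{\e}{{\rm e}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ppi}{{\boldsymbol\pi}}
\newcommand{\eeta}{{\boldsymbol\eta}}
\newcommand{\lip}{{\rm lip}}
\newcommand{\Lip}{{\rm Lip}}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\div}{{\rm div}}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

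\title[Upper gradients on weighted Banach spaces]{Upper gradients on weighted Banach spaces and tensorisation of Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sobolev space, weighted Banach space, Radon--Nikod\'ym property, tensorisation}
\subjclass[2020]{46E36, 46B22, 53C23}

\begin{document}
\begin{abstract}
On a separable Banach space with the Radon--Nikod\'ym property, equipped with an arbitrary boundedly finite measure, we prove for every $p\in[1,\infty]$ that test plans, vector fields with divergence, and relaxation of gradients give the same tangent distribution and the same Sobolev space. We compute the minimal weak upper gradient of a Lipschitz function from its directional derivatives, and we show that the Radon--Nikod\'ym property is necessary for this. If the dual is not separable, Lipschitz functions need not be dense in the Sobolev space. Finally, we prove that Sobolev spaces tensorise on arbitrary metric measure spaces.
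\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
There are three natural ways to build a Sobolev space over $\R^n$ when the Lebesgue measure is replaced by a Radon measure $\mu$. G.\ Bouchitt\'e, G.\ Buttazzo, and P.\ Seppecher \cite{BBS} call a direction tangent to $\mu$ if it is the value of a vector field whose divergence is a function. V.\ Zhikov \cite{Zhi} closes the graph of the gradient and discards the directions that appear as gradients of zero. One can also forget the linear structure and ask for an upper gradient along test plans, following L.\ Ambrosio, N.\ Gigli, and G.\ Savar\'e \cite{AGS1}. D.\ Lu\v ci\'c, E.\ Pasqualetto, and T.\ Rajala \cite{LPR} proved that for $p=2$ the three approaches give the same tangent distribution $T_\mu$ and the same Sobolev space. They deduced that the minimal weak upper gradient of a Lipschitz function is the norm of the projection on $T_\mu$ of its Alberti--Marchese gradient \cite{AM}. Our first aim is to find the exact range of validity of this result, with respect to both the exponent and the ambient space.

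The closest later contributions are the following.
\begin{itemize}
\item Pasqualetto and Rajala \cite{PR} treated finite measures on a separable Banach space $\B$, for $1<p<\infty$. Assuming the Radon--Nikod\'ym property (or, in some statements, reflexivity), they described the Sobolev space and the minimal weak upper gradient through vector fields with divergence. They identified the tangent distribution with the one given by test plans when, in addition, $\B^*$ is separable. They also recorded as open the question whether Lipschitz functions are always strongly dense in $W^{1,p}(\B,\mu)$.
\item For $p=1$, M.\ S.\ Gelli and Lu\v ci\'c \cite{GL} compared the various definitions on weighted $\R^n$, and proved their equivalence for $\rm BV$ functions. The equivalence of the purely metric definitions, for all $p<\infty$, is proven in \cite{AILP}.
\item Ambrosio, L.\ Gennaioli, Savar\'e, and A.\ Shaposhnikov \cite{AGSS} proved that Lipschitz functions are a.e.\ Gateaux differentiable with respect to any non-degenerate log-concave measure on a separable Banach space, and discussed the relation with the tangent distribution.
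\end{itemize}

Our main result is Theorem \ref{thm:main}. It says that the three approaches agree for \emph{every} $p\in[1,\infty]$ and every boundedly finite measure, on \emph{every} separable Banach space with the Radon--Nikod\'ym property. Moreover, each Lipschitz function $f$ with bounded support is Gateaux differentiable along $T_\mu(x)$ at $\mu$-a.e.\ point $x$, and
\[
|D_\mu f|(x)=\sup\big\{\partial_w f(x)\;\big|\;w\in T_\mu(x),\ \|w\|\leq1\big\}.
\]
Compared with \cite{PR}, we add the exponents $1$ and $\infty$, remove the assumption on $\B^*$, and obtain the formula above. The statement cannot be extended further:
\begin{itemize}
\item If $\B$ fails the Radon--Nikod\'ym property, then for some measure no distribution gives the formula, even for linear functions (Theorem \ref{thm:RNP}).
\item In Theorem \ref{thm:main} the graph of the gradient is closed in a weak topology. For $p<\infty$, the norm topology can be used for all measures if and only if $\B^*$ is separable (Theorem \ref{thm:strong}). Indeed, if $\B^*$ is not separable, there is a compactly supported measure for which Lipschitz functions are \emph{not} dense in $W^{1,p}(\B,\mu)$ (Theorem \ref{thm:nondense}). This answers the question in \cite{PR}.
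\end{itemize}
Recall that $T_\mu$ depends on $p$ \cite{DS}. We do not obtain a formula for it in terms of a density of $\mu$, as is done in \cite{DS} on the real line.
\medskip

One application given in \cite{LPR} is that a Sobolev function on a product of weighted Euclidean spaces has Sobolev slices, and that
\[
|D_{\mu\otimes\nu}f|^2(x,y)=|D_\mu f(\cdot,y)|^2(x)+|D_\nu f(x,\cdot)|^2(y).
\]
The \emph{tensorisation problem}, which goes back to \cite{AGS3}, asks whether this identity holds on all products of metric measure spaces, and whether conversely every function with Sobolev slices and $p$-integrable partial gradients is Sobolev. The answer was known to be positive for $\sf RCD$ spaces \cite{AGS3}, when one factor is doubling and supports a Poincar\'e inequality \cite{APS,GH,ERS1,GGN}, and for $p=2$ when the Sobolev spaces of the factors can be renormed by Dirichlet forms \cite{ERS2}. To our knowledge the general case was open. In Section \ref{s:tens} we prove that the answer is positive for \emph{all} metric measure spaces and all $p\in[1,\infty]$; see Theorem \ref{thm:tens}. On the other hand, the algebraic tensor product of the two Sobolev spaces need not be dense (Remark \ref{rmk:tensor}), which answers a question in \cite{ERS2}.

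The idea of regularising in one variable, by a contraction that does not increase the energy in the other variable, comes from \cite{AGS3}, where the heat flow is used. We use instead the nonlinear resolvent of an energy defined at a positive scale. Section \ref{s:tens} is independent of Section \ref{s:char}.

\section*{List of symbols}
\begin{center}
\begin{tabular}{p{2.3cm}p{11.5cm}}
$\hat\ppi$, $\varrho_\ppi$ & The measure $\ppi\otimes\mathcal L_1$ and the density in \eqref{eq:bar}.\\
$|D_\mu f|$ & Minimal weak upper gradient. See Definition \ref{def:Sob}.\\
$\A$, $\chi_R$ & Test algebra and cut-off functions. See Definition \ref{def:alg}.\\
$D_q$, $D_q^b$ & Vector fields with divergence. See Section \ref{ss:Banach}.\\
$T_\mu$ & Tangent distribution. See Definition \ref{def:T}.\\
$\mathscr G$, $G(f)$ & Closed graph and $G$-gradients. See Definition \ref{def:G}.\\
$G_\X$, $G_\Y$ & Partial gradients on a product. See Theorem \ref{thm:tens}.\\
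$S_r$ & Slope at scale $r$. See \eqref{eq:S}.
\end{tabular}
\end{center}

\section{Preliminaries}
\subsection{Sobolev calculus on metric measure spaces}
A \textbf{metric measure space} $(\X,\sfd,\mu)$ is a complete and separable metric space with a Borel measure $\mu\neq0$ that is finite on bounded sets. Throughout, $p\in[1,\infty]$ is fixed and $q$ is its conjugate exponent. We write $\mathcal L_1$ for the Lebesgue measure on $[0,1]$, $\e(\gamma,t)=\e_t(\gamma)\coloneqq\gamma_t$ for the evaluation maps, and $|\dot\gamma_t|$ for the metric speed. If $\ppi$ is a measure on curves, then $\hat\ppi\coloneqq\ppi\otimes\mathcal L_1$.

\begin{definition}[Test plan]
A \textbf{$q$-test plan}, or simply a \textbf{test plan}, is a Borel probability measure $\ppi$ on $C([0,1],\X)$, concentrated on absolutely continuous curves, such that $|\dot\gamma_t|\in L^q(\hat\ppi)$ and $(\e_t)_*\ppi\leq C\mu$ for some $C>0$ and all $t\in[0,1]$.
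\end{definition}
Almost every curve of a test plan lies in ${\rm spt}(\mu)$. By H\"older's inequality,
\begin{equation}\label{eq:bar}
\e_*\big((1+|\dot\gamma_t|)\hat\ppi\big)=\varrho_\ppi\,\mu,\quad\text{ for some }\varrho_\ppi\in L^q(\mu).
\end{equation}

\begin{definition}[Sobolev space \cite{AGS1,AGS2}]\label{def:Sob}
We say that $H\geq0$ \textbf{bounds $f$ along $\ppi$} if for $\ppi$-a.e.\ $\gamma$ we have $f\circ\gamma\in W^{1,1}(0,1)$ and $|(f\circ\gamma)'_t|\leq H(\gamma_t)|\dot\gamma_t|$ for a.e.\ $t$. A function $H\in L^p(\mu)$ is a \textbf{weak upper gradient} of $f\in L^p(\mu)$ if it bounds $f$ along every test plan. The functions having one form the \textbf{Sobolev space} $W^{1,p}(\X,\mu)$.
\end{definition}
Weak upper gradients are stable under countable infima, so there is a minimal one, $|D_\mu f|$. The norm of $W^{1,p}(\X,\mu)$ is $\|f\|_{L^p}+\||D_\mu f|\|_{L^p}$. Since $t\mapsto f\circ\e_t$ is continuous in $L^1(\ppi)$, we have
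\begin{equation}\label{eq:int}
\int|f(\gamma_1)-f(\gamma_0)|\,\d\ppi\leq\int|D_\mu f|(\gamma_t)|\dot\gamma_t|\,\d\hat\ppi.
\end{equation}
The next lemma is a variant of the existence of master test plans \cite{P}.

\begin{lemma}\label{lem:master}
Let $\mu$ be finite, and let $\mathscr C$ be the set of pairs $(f,H)$ such that $H$ is a weak upper gradient of $f$. If $p<\infty$, then $\mathscr C$ is closed in $L^p\times L^p$. If $p=\infty$, its intersection with any closed ball of $L^\infty\times L^\infty$ is closed in $L^1\times L^1$. Moreover, there is a countable family $\Pi_\X$ of test plans such that $(f,H)\in\mathscr C$ whenever $f,H\in L^p(\mu)$ and $H$ bounds $f$ along every $\ppi\in\Pi_\X$.
\end{lemma}
\begin{proof}
Let $\mathscr C_\ppi$ be the set of pairs in $L^p\times L^p$ such that $H$ bounds $f$ along $\ppi$. Suppose that $(f_n,H_n)\in\mathscr C_\ppi$ converge to $(f,H)$ in the stated sense. By \eqref{eq:bar}, along a subsequence we have $f_n\circ\gamma\to f\circ\gamma$ and $H_n(\gamma)|\dot\gamma|\to H(\gamma)|\dot\gamma|$ in $L^1(0,1)$ for $\ppi$-a.e.\ $\gamma$. Hence $(f,H)\in\mathscr C_\ppi$, and so $\mathscr C=\bigcap_\ppi\mathscr C_\ppi$ is closed. In a separable metric space, an intersection of closed sets equals the intersection of countably many of them. This gives $\Pi_\X$; for $p=\infty$, apply it to each ball of integer radius.
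\end{proof}

The \textbf{asymptotic slope} of a Lipschitz function is $\lip_a(\varphi)(x)\coloneqq\inf_{r>0}\Lip(\varphi;B_r(x))$. The following result is due to \cite{AGS2} for $p>1$, and to \cite{EB,AILP} for $p=1$.
\begin{theorem}[Density in energy]\label{thm:energy}
Let $p<\infty$ and $f\in W^{1,p}(\X,\mu)$. Then there are Lipschitz functions $\varphi_n$ with bounded support such that $\varphi_n\to f$ and $\lip_a(\varphi_n)\to|D_\mu f|$ in $L^p(\mu)$.
\end{theorem}

\subsection{Weighted Banach spaces}\label{ss:Banach}
From now on $\B\neq\{0\}$ is a separable Banach space, and $\mu$ is boundedly finite on $\B$. The space $\B$ has the \textbf{Radon--Nikod\'ym property} if every absolutely continuous curve in $\B$ is a.e.\ differentiable; it is equivalent to ask this of Lipschitz curves \cite[Theorem 5.21]{BL}. We denote by $L^p_{w^*}(\mu;\B^*)$ the space of weakly$^*$ Borel maps $\omega\colon\B\to\B^*$ with $\|\omega\|\in L^p(\mu)$. Recall that for a separable Banach space $\E$, a $\sigma$-finite measure, and $1\leq r<\infty$, the dual of $L^r(\E)$ is $L^{r'}_{w^*}(\E^*)$. A function is \textbf{cylindrical} if it has the form $\psi(\ell_1,\dots,\ell_k)$ with $\psi\in C^\infty(\R^k)$ and $\ell_i\in\B^*$.

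\begin{definition}[Test algebra]\label{def:alg}
A \textbf{test algebra} is an algebra $\A$ of Lipschitz, everywhere Gateaux differentiable functions with bounded support, such that:
\begin{itemize}
\item[\rm i)] $\A$ is stable under multiplication by cylindrical functions.
\item[\rm ii)] For some $\chi\colon\B\to[0,1]$ equal to $1$ on the unit ball, $\chi_R\coloneqq\chi(\cdot/R)\in\A$ for all $R\geq1$.
\end{itemize}
\end{definition}
On $\R^n$ one can take $C_c^\infty(\R^n)$. Test algebras always exist, because $\B$ has an equivalent Gateaux differentiable norm. If $\B^*$ is separable, there is a Fréchet differentiable one, and $\A$ can be taken inside $C^1(\B)$; see \cite[Chapter II]{DGZ}. We fix any test algebra. If $h$ is integrable on bounded sets, then
\begin{equation}\label{eq:U}
\int\varphi h\,\d\mu=0\ \text{ for all }\varphi\in\A\quad\Longrightarrow\quad h=0\ \ \mu\text{-a.e.},
\end{equation}
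since cylindrical functions determine the finite measures $\chi_Rh\mu$.

Let $D_q$ be the space of those $v\in L^q(\mu;\B)$ having a \textbf{divergence} $\div_\mu v\in L^q(\mu)$, that is,
\[
\int\d\varphi(v)\,\d\mu=-\int\varphi\,\div_\mu v\,\d\mu,\quad\text{ for every }\varphi\in\A.
\]
If $v\in D_q$ and $\varphi\in\A$, then $\varphi v\in D_q$ and $\div_\mu(\varphi v)=\varphi\,\div_\mu v+\d\varphi(v)$. Let $D_q^b$ consist of the fields in $D_q$ that vanish, together with their divergence, outside a bounded set. A \textbf{distribution} is a family of closed subspaces of $\B$ of the form $V(x)={\rm cl}\{u_i(x):i\in\N\}$, with $u_i\colon\B\to\B$ Borel. Distributions are compared in the $\mu$-a.e.\ sense.

\begin{definition}[Tangent distribution]\label{def:T}
Let $\{v_i\}_{i\in\N}$ be a countable $\mathbb Q$-linear subspace of $D_q^b$, dense for the norm of $L^1(\mu;\B)$. We set $T_\mu(x)\coloneqq{\rm cl}\{v_i(x):i\in\N\}$.
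\end{definition}
If $v\in D_q$, then $\chi_Rv$ is an a.e.\ limit of fields $v_i$. Thus $T_\mu$ is the smallest distribution containing every $v\in D_q$, as in \cite{BBS}. We now recall the approach of \cite{Zhi}.

\begin{definition}[$G$-gradient]\label{def:G}
Let $\mathscr G$ be the closure of $\{(\varphi,\d\varphi):\varphi\in\A\}$ in $L^p(\mu)\times L^p_{w^*}(\mu;\B^*)$, for the weak topology induced by $L^q(\mu)\times L^q(\mu;\B)$. We set $G(f)\coloneqq\{\omega:(f,\omega)\in\mathscr G\}$.
\end{definition}
The annihilator of the graph is $\{(\div_\mu v,v):v\in D_q\}$. By the bipolar theorem,
\begin{equation}\label{eq:bipolar}
\omega\in G(f)\quad\Longleftrightarrow\quad\int\omega(v)\,\d\mu=-\int f\,\div_\mu v\,\d\mu\ \text{ for every }v\in D_q.
\end{equation}

Finally, we need the stationary case of \cite[Theorem 7.1]{AT}.
\begin{theorem}[Superposition principle]\label{thm:sup}
Let $\lambda$ be a Borel probability measure on $\R^\N$ and let $c_j\in L^1(\lambda)$, $j\in\N$. Suppose that $\int\sum_jc_j\,\partial_jF\,\d\lambda=0$ for every $C^1$ function $F$ of finitely many coordinates that is bounded together with its gradient. Then there is a probability measure on $C([0,1],\R^\N)$, all of whose time marginals equal $\lambda$, concentrated on curves $y$ whose coordinates are absolutely continuous and solve $\dot y^j=c_j(y)$.
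\end{theorem}

\section{Characterisation of the Sobolev space on weighted Banach spaces}\label{s:char}
\subsection{Test plans and vector fields}
Passing from plans to vector fields by averaging, and back by superposition, is a known strategy \cite{LP,PR}. We give versions of the two steps that work for all exponents.

\begin{lemma}[From plans to vector fields]\label{lem:plan}
Let $\ppi$ be a test plan on $(\B,\mu)$ concentrated on a.e.\ differentiable curves. Then:
\begin{itemize}
\item[\rm i)] $\dot\gamma_t\in T_\mu(\gamma_t)$ holds $\hat\ppi$-a.e.
\item[\rm ii)] If $\omega\in G(f)$, then for $\ppi$-a.e.\ $\gamma$ we have $f\circ\gamma\in W^{1,1}(0,1)$ and $(f\circ\gamma)'_t=\omega(\gamma_t)(\dot\gamma_t)$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\e_*\hat\ppi=\rho\mu$, with $\rho$ bounded. For a real or $\B$-valued $Z\in L^1(\hat\ppi)$, let $PZ(x)$ be $\rho(x)$ times the conditional expectation of $Z$ given $\e=x$. The operator $P$ is bounded from $L^r(\hat\ppi)$ to $L^r(\mu)$ for every $r\in[1,\infty]$. Take a bounded Borel function $g=g(\gamma)$ and $\theta\in C^1_c(0,1)$, and set $v\coloneqq P(g\theta\dot\gamma)$. For $\varphi\in\A$,
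\[
\int\d\varphi(v)\,\d\mu=\int g\theta\,(\varphi\circ\gamma)'\,\d\hat\ppi=-\int g\theta'\,\varphi(\gamma_t)\,\d\hat\ppi.
\]
Hence $v\in D_q$ and $\div_\mu v=P(g\theta')$. If $\omega\in G(f)$, then \eqref{eq:bipolar} gives
\[
\int g(\gamma)\int_0^1\big(\theta'(t)f(\gamma_t)+\theta(t)\,\omega(\gamma_t)(\dot\gamma_t)\big)\,\d t\,\d\ppi=0.
\]
As $g$ is arbitrary and countably many $\theta$ suffice, ii) follows.

The products $g\theta$ span a dense subspace of $L^1(\|\dot\gamma_t\|\hat\ppi)$. Thus $P(1_E\dot\gamma)\in T_\mu$ a.e., for every Borel set $E$ of pairs $(\gamma,t)$. Take $E=\{\|\dot\gamma_t-w\|\leq\varepsilon\}$, where $w\in\B$. Then $\|P(1_E\dot\gamma)-wP1_E\|\leq\varepsilon P1_E$, so ${\rm dist}(w,T_\mu(x))\leq\varepsilon$ for a.e.\ $x$ with $P1_E(x)>0$. Since $P1_E(\gamma_t)>0$ a.e.\ on $E$, we get ${\rm dist}(\dot\gamma_t,T_\mu(\gamma_t))\leq2\varepsilon$ a.e.\ on $E$. Letting $w$ range in a countable dense set and $\varepsilon\to0$ proves i).
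\end{proof}

In the opposite direction, we add one variable to make the vector field divergence-free. Let $\E\subseteq\B^*$ be a closed separable subspace that norms $\B$, so that $\B\subseteq\E^*$ isometrically.

\begin{lemma}[From vector fields to plans]\label{lem:field}
Let $v\colon\B\to\E^*$ be weakly$^*$ Borel and let $h\colon\B\to\R$ be Borel. Assume that both vanish outside a bounded Borel set $K$ with $\mu(K)>0$, that $\|v\|,h\in L^q(\mu)$, and that
\begin{equation}\label{eq:cyl}
\int v(\d c)\,\d\mu=-\int ch\,\d\mu
\end{equation}
for every cylindrical $c$ built from elements of $\E$. Then there is a probability measure $\eeta$ on absolutely continuous curves $(\gamma,s)$ in $\B\times\R$ such that $(\gamma_t,s_t)$ has law $\mu(K)^{-1}\mu|_K\otimes\mathcal L_1$ for every $t$, and $\eeta$-a.e.
\begin{equation}\label{eq:ode}
\gamma_t=\gamma_0+\int_0^t(1-2s_\tau)\,v(\gamma_\tau)\,\d\tau,\qquad\dot s_t=-s_t(1-s_t)\,h(\gamma_t),
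\end{equation}
the integral being a weak$^*$ integral in $\E^*$. In particular, the law of $\gamma$ is a test plan.
\end{lemma}
\begin{proof}
Let $(\ell_j)$ be dense in the unit ball of $\E$. The map $\iota(x,s)\coloneqq(s,\ell_1(x),\ell_2(x),\dots)$ is continuous and injective, so it has a Borel image and a Borel inverse. If $F$ is a smooth function of $s$ and of finitely many $\ell_j(x)$, then \eqref{eq:cyl} and an integration by parts in $s$ give
\[
\int_K\int_0^1\big((1-2s)\,v(\d_xF)-s(1-s)\,h\,\partial_sF\big)\,\d s\,\d\mu=0.
\]
This extends to $F$ of class $C^1$, as $K$ is bounded. Apply Theorem \ref{thm:sup} to the image of $\mu(K)^{-1}\mu|_K\otimes\mathcal L_1$ under $\iota$. For almost every resulting curve $y$, we can write $y_t=\iota(\gamma_t,s_t)$ for a.e.\ $t$ and for all rational $t$. For two such times $t<t'$,
\[
\|\gamma_{t'}-\gamma_t\|=\sup_j|\ell_j(\gamma_{t'}-\gamma_t)|\leq\int_t^{t'}|1-2s_\tau|\,\|v(\gamma_\tau)\|\,\d\tau.
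\]
The integrand belongs to $L^q$ of the product measure. Hence $\gamma$ extends to an absolutely continuous curve in $\B$, which depends on $y$ in a Borel way. By continuity $y=\iota(\gamma,s)$ at all times, and the statement follows.
\end{proof}
The lemma applies to every $v\in D_q^b$ with $h=\div_\mu v$: to get \eqref{eq:cyl}, test with $c\chi_R$ for large $R$. In this case the integral in \eqref{eq:ode} is a Bochner integral, so $\gamma$ is a.e.\ differentiable and
\begin{equation}\label{eq:vel}
\dot\gamma_t=(1-2s_t)\,v(\gamma_t),\quad\hat\eeta\text{-a.e.}
\end{equation}

\subsection{Identification of the tangent distribution and of the minimal weak upper gradient}
We write $\partial_wf(x)\coloneqq\lim_{\tau\to0}\big(f(x+\tau w)-f(x)\big)/\tau$ when the limit exists.

\begin{theorem}[Characterisation of upper gradients]\label{thm:main}
Let $\B$ be a separable Banach space with the Radon--Nikod\'ym property, $\mu$ a boundedly finite Borel measure on $\B$, and $p\in[1,\infty]$. Then:
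\begin{itemize}
\item[\rm i)] $T_\mu$ is the smallest distribution $V$ such that $\dot\gamma_t\in V(\gamma_t)$ holds $\hat\ppi$-a.e.\ for every test plan $\ppi$.
\item[\rm ii)] $G(0)$ consists of those $\omega\in L^p_{w^*}(\mu;\B^*)$ such that $\omega(x)$ vanishes on $T_\mu(x)$ for $\mu$-a.e.\ $x$.
\item[\rm iii)] A function $f\in L^p(\mu)$ belongs to $W^{1,p}(\B,\mu)$ if and only if $G(f)\neq\emptyset$, and if and only if there is $0\leq H\in L^p(\mu)$ with
\begin{equation}\label{eq:ibp}
\bigg|\int f\,\div_\mu v\,\d\mu\bigg|\leq\int H\|v\|\,\d\mu,\quad\text{ for every }v\in D_q.
\end{equation}
In this case $\d_\mu f(x)\coloneqq\omega(x)|_{T_\mu(x)}$ does not depend on $\omega\in G(f)$, and
\[
|D_\mu f|=\|\d_\mu f\|_{T_\mu^*}=\min_{\omega\in G(f)}\|\omega\|,\quad\mu\text{-a.e.}
\]
\item[\rm iv)] If $f\in W^{1,p}(\B,\mu)$ is Lipschitz, then for $\mu$-a.e.\ $x$ we have $\partial_wf(x)=\d_\mu f(x)(w)$ for every $w\in T_\mu(x)$. In particular,
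\[
|D_\mu f|(x)=\sup\big\{\partial_wf(x)\;\big|\;w\in T_\mu(x),\ \|w\|\leq1\big\}.
\]
\end{itemize}
\end{theorem}
\begin{proof}
\textsc{Step 1.} The distribution $T_\mu$ has the property in i) by Lemma \ref{lem:plan}. If $V$ has it too, then \eqref{eq:vel} shows that every $v\in D_q^b$ lies in $V$ a.e. This proves i).

If $\omega\in G(0)$ and $v\in D_q$, then \eqref{eq:bipolar} gives $\int\varphi\,\omega(v)\,\d\mu=0$ for all $\varphi\in\A$. By \eqref{eq:U}, $\omega(v)=0$ a.e., so $\omega$ vanishes on $T_\mu$. The converse is immediate from \eqref{eq:bipolar}. This proves ii), and shows that $\d_\mu f$ is well defined.

\textsc{Step 2.} We claim that every weak upper gradient $H$ of $f$ satisfies \eqref{eq:ibp}. Let $v\in D^b_q$, let $h\coloneqq\div_\mu v$, and take $\eeta$ as in Lemma \ref{lem:field}. For $\eeta$-a.e.\ curve, the function $t\mapsto(1-2s_t)f(\gamma_t)$ belongs to $W^{1,1}(0,1)$, with derivative
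\[
(1-2s_t)(f\circ\gamma)'_t+2s_t(1-s_t)\,f(\gamma_t)h(\gamma_t).
\]
This derivative is $\hat\eeta$-integrable. Its integral is zero, because the law of $(\gamma_t,s_t)$ does not depend on $t$. By \eqref{eq:vel}, the first term is at most $(1-2s_t)^2H(\gamma_t)\|v(\gamma_t)\|$ in absolute value. Since $\int_0^12s(1-s)\,\d s=\int_0^1(1-2s)^2\,\d s=1/3$, we obtain \eqref{eq:ibp} for $v$. For a general $v\in D_q$, apply this to $\chi_Rv$ and let $R\to\infty$.

\textsc{Step 3.} Suppose that \eqref{eq:ibp} holds. By the Hahn--Banach theorem, $v\mapsto-\int f\,\div_\mu v\,\d\mu$ extends to a functional of norm at most $1$ on $L^1(H\mu;\B)$. This functional is represented by a weakly$^*$ Borel map $\omega_0$ with $\|\omega_0\|\leq1$. By \eqref{eq:bipolar}, $\omega\coloneqq H\omega_0$ belongs to $G(f)$, and $\|\omega\|\leq H$.

Conversely, if $\omega\in G(f)$, then Lemma \ref{lem:plan} shows that $\|\d_\mu f\|_{T_\mu^*}$ is a weak upper gradient of $f$. (It is Borel, being the supremum of $\omega(v_i)/\|v_i\|$ with the convention $0/0=0$.) Thus $|D_\mu f|\leq\|\d_\mu f\|_{T_\mu^*}\leq\|\omega\|$. Equality holds for the $\omega$ obtained from $H=|D_\mu f|$. This proves iii).

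\textsc{Step 4.} Let $f$ be as in iv) and $\omega\in G(f)$. Take $\eeta$ associated with one of the fields $v_i$ of Definition \ref{def:T}. For $\hat\eeta$-a.e.\ $(\gamma,s,t)$ we have $s_t\neq1/2$, formula \eqref{eq:vel} holds, and $f\circ\gamma$ is differentiable at $t$ with derivative $\omega(\gamma_t)(\dot\gamma_t)$. As $f$ is Lipschitz, $f(\gamma_t+\tau\dot\gamma_t)=f(\gamma_{t+\tau})+o(\tau)$. Therefore
\[
\partial_{v_i(x)}f(x)=\omega(x)(v_i(x)),\quad\text{ for }\mu\text{-a.e.\ }x\text{ and every }i\in\N.
\]
The difference quotients of $f$ are equi-Lipschitz functions of the direction, so the identity extends to the closure $T_\mu(x)$ of $\{v_i(x)\}_i$.
\end{proof}

\begin{remark}
By item i), $T_\mu$ does not depend on $\A$. In $\R^n$, item iv) gives Fr\'echet differentiability along $T_\mu(x)$, so for $p=2$ we recover the formula of \cite{LPR}. The Radon--Nikod\'ym property was only used to apply Lemma \ref{lem:plan} to all test plans, and it is not needed for the plans in \eqref{eq:vel}. Hence Lipschitz functions are a.e.\ Gateaux differentiable along $T_\mu$ in every separable Banach space. For log-concave measures, an argument of the same kind as Step 4 appears in \cite{AGSS}.
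\end{remark}

\subsection{Necessity of the Radon--Nikod\'ym property}
For the rest of this section, fix $e\in\B$ and $\ell_0\in\B^*$ with $\|e\|=\|\ell_0\|=\ell_0(e)=1$.

\begin{theorem}\label{thm:RNP}
Suppose that $\B$ fails the Radon--Nikod\'ym property. Then there is a compactly supported probability measure $\mu$ on $\B$ such that, for every $p\in[1,\infty]$, no distribution $V$ satisfies $|D_\mu\ell|=\|\ell|_V\|$ $\mu$-a.e.\ for all $\ell\in\B^*$.
\end{theorem}
\begin{proof}
Take a Lipschitz curve $c_1\colon[0,1]\to\B$ that is not a.e.\ differentiable. The same is true of $c(t)\coloneqq c_1(t)+\big(t-\ell_0(c_1(t))\big)e$, and $\ell_0(c(t))=t$. Let $\mu\coloneqq c_*\mathcal L_1$ and suppose that $V$ exists.

The curves $t\mapsto c((s+t)/2)$, with $s$ uniform in $[0,1]$, form a test plan along which $\ell_0$ has derivative $1/2$. Hence $|D_\mu\ell_0|>0$ a.e., and there is a Borel map $w$ with $w(t)\in V(c(t))$ and $\ell_0(w(t))=1$ for a.e.\ $t$. Almost every curve of any test plan has the form $\gamma=c\circ\tau$, where $\tau=\ell_0\circ\gamma$ satisfies $|\tau'|\leq|\dot\gamma|$. By the chain rule, $|D_\mu\ell|(c(t))\leq|(\ell\circ c)'(t)|$ for a.e.\ $t$. Applying this to $\ell-a\ell_0$ we get, for a.e.\ $t$,
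\[
|\ell(w(t))-a|\leq\|w(t)\|\,|(\ell\circ c)'(t)-a|,\quad\text{ for every }a\in\mathbb Q.
\]
It follows that $\ell(w(t))=(\ell\circ c)'(t)$ a.e. Letting $\ell$ range in a norming sequence, we obtain $\|w\|\leq\Lip(c)$ and $c(t)=c(0)+\int_0^tw$ as a Bochner integral. Thus $c$ is a.e.\ differentiable, a contradiction.
\end{proof}

\subsection{Strong approximation}
The next construction uses a Cantor set in a non-separable dual, in the manner of C.\ Stegall \cite{St}. Non-reflexive Sobolev spaces on infinite products of intervals were found in \cite{ACD}. The theorem applies, for instance, to $\B=\ell^1$.

\begin{theorem}[Lipschitz functions need not be dense]\label{thm:nondense}
Suppose that $\B^*$ is not separable. Then there are a probability measure $\mu$ with compact support $\X\subseteq\B$, a function $f\in C(\X)$, and $\delta>0$ such that, for every $p\in[1,\infty]$, we have $f\in W^{1,p}(\B,\mu)$ and
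\[
\int|D_\mu(f-g)|\,\d\mu\geq\frac\delta4,\quad\text{ for every Lipschitz function }g\colon\X\to\R.
\]
\end{theorem}
\begin{proof}
\textsc{Step 1.} Let $\B_0\coloneqq\ker\ell_0$. Its dual is not separable, so for some $\delta>0$ the unit ball of $\B_0^*$ contains an uncountable set $\Xi$ whose points are at mutual distance greater than $\delta$. The ball is compact and metrisable in the weak$^*$ topology. After discarding countably many points, $\Xi$ has no isolated points in this topology.

By induction on the length $|\sigma|$ of a finite binary word $\sigma$, we choose unit vectors $e_\sigma\in\B_0$ and weakly$^*$ closed subsets $U_\sigma$ of the ball, whose relative interiors meet $\Xi$, such that $U_{\sigma0}\cup U_{\sigma1}\subseteq U_\sigma$ and
\[
\xi_1(e_\sigma)-\xi_0(e_\sigma)\geq\delta,\quad\text{ for all }\xi_0\in U_{\sigma0}\text{ and }\xi_1\in U_{\sigma1}.
\]
To do so, pick two points of $\Xi$ in the interior of $U_\sigma$, a unit vector on which they differ by more than $\delta$, and small closed neighbourhoods of them. We also make the weak$^*$ diameter of $U_\sigma$ at most $2^{-|\sigma|}$. For $z\in\{0,1\}^\N$, let $\xi(z)$ be the only point that lies in $U_\sigma$ for all initial words $\sigma$ of $z$. The map $\xi$ is weakly$^*$ continuous.

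\textsc{Step 2.} Let $\mathbb P$ be the uniform product probability on pairs $(z,\tau)$, where $z\in\{0,1\}^\N$ and $\tau=(\tau_\sigma)_\sigma$ has entries in $[0,1]$. Set
\[
\kappa(z)\coloneqq\sum_{n\geq1}8^{-n}z_n,\qquad y(\tau)\coloneqq\sum_\sigma4^{-|\sigma|}\tau_\sigma e_\sigma,\qquad\Phi(z,\tau)\coloneqq\kappa(z)e+y(\tau).
\]
Let $\mu\coloneqq\Phi_*\mathbb P$; its support $\X$ is the image of $\Phi$. The formula $f(\kappa(z)e+y)\coloneqq\xi(z)(y)$ defines a continuous function on $\X$. The image of $\kappa$ is totally disconnected, so $z$ is constant along any curve in $\X$. Hence $1$ is a weak upper gradient of $f$.

\textsc{Step 3.} Let $g$ be $L$-Lipschitz and $u\coloneqq f-g$. Fix a word $\sigma$ of length $n$, and let $\mathbb P_\sigma$ be $\mathbb P$ conditioned on $z$ starting with $\sigma$. Let $\tau^t$ be obtained from $\tau$ by replacing $\tau_\sigma$ with $(\tau_\sigma+t)/2$. Under $\mathbb P_\sigma$, the pair $(z,\tau^t)$ has law at most $2\mathbb P_\sigma$. So the curves $\gamma_t=\Phi(z,\tau^t)$, which have speed $4^{-n}/2$, form a test plan. Setting $\Delta u(z,\tau)\coloneqq2\cdot4^n\big(u(\gamma_1)-u(\gamma_0)\big)$, we get from \eqref{eq:int} that
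\[
\int|\Delta u|\,\d\mathbb P_\sigma\leq2\int|D_\mu u|\circ\Phi\,\d\mathbb P_\sigma.
\]
Let $z'$ be $z$ with its $(n+1)$-th digit changed; this preserves $\mathbb P_\sigma$. Since $\Delta f(z,\tau)=\xi(z)(e_\sigma)$, we have $|\Delta f(z,\tau)-\Delta f(z',\tau)|\geq\delta$. On the other hand,
\begin{equation}\label{eq:flip}
|\Delta g(z,\tau)-\Delta g(z',\tau)|\leq4\cdot4^nL\,8^{-n-1}=L\,2^{-n-1}.
\end{equation}
Thus $2\int|\Delta u|\,\d\mathbb P_\sigma\geq\delta-L2^{-n-1}$. Averaging over the words of length $n$, we obtain $4\int|D_\mu u|\,\d\mu\geq\delta-L2^{-n-1}$. Now let $n\to\infty$.
\end{proof}

\begin{theorem}[Strong approximation]\label{thm:strong}
Let $\B$ have the Radon--Nikod\'ym property and let $p<\infty$. Then the following are equivalent:
\begin{itemize}
\item[\rm i)] $\B^*$ is separable.
\item[\rm ii)] For every $\mu$, the space $\mathscr G$ is the norm closure of $\{(\varphi,\d\varphi):\varphi\in\A\}$.
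\item[\rm iii)] For every $\mu$, Lipschitz functions are dense in $W^{1,p}(\B,\mu)$.
\end{itemize}
\end{theorem}
\begin{proof}
If $\omega\in G(f)$ and $\varphi\in\A$, then $|D_\mu(f-\varphi)|\leq\|\omega-\d\varphi\|$ by Theorem \ref{thm:main}. So ii) implies iii), and iii) implies i) by Theorem \ref{thm:nondense}.

Assume i). Then $L^p_{w^*}(\mu;\B^*)=L^p(\mu;\B^*)$ by Pettis' theorem, and its dual is $L^q_{w^*}(\mu;\B^{**})$. By the Hahn--Banach theorem, it suffices to show that if $(h,v)\in L^q(\mu)\times L^q_{w^*}(\mu;\B^{**})$ annihilates the graph, then $v$ takes values in $\B$. Testing with $c\chi_R$, we see that $\chi_Rv$ and $\chi_Rh+v(\d\chi_R)$ satisfy the assumptions of Lemma \ref{lem:field} with $\E=\B^*$. The resulting curves are a.e.\ differentiable in $\B$. Differentiating \eqref{eq:ode} against a dense sequence in $\B^*$ gives $(1-2s_t)(\chi_Rv)(\gamma_t)=\dot\gamma_t\in\B$ a.e. Hence $v(x)\in\B$ for a.e.\ $x\in B_R(0)$, and $R$ is arbitrary.
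\end{proof}

\section{Tensorisation of the Sobolev space}\label{s:tens}
Let $(\X,\sfd_\X,\mu)$ and $(\Y,\sfd_\Y,\nu)$ be metric measure spaces. We give $\X\times\Y$ the distance $(\sfd_\X^2+\sfd_\Y^2)^{1/2}$ and the measure $\mm\coloneqq\mu\otimes\nu$. A curve $\gamma=(\alpha,\beta)$ satisfies $|\dot\gamma|^2=|\dot\alpha|^2+|\dot\beta|^2$. The \textbf{slices} of a function are $f^{(y)}\coloneqq f(\cdot,y)$ and $f_{(x)}\coloneqq f(x,\cdot)$.

\begin{theorem}[Tensorisation]\label{thm:tens}
Let $p\in[1,\infty]$ and $f\in L^p(\mm)$. Then $f\in W^{1,p}(\X\times\Y,\mm)$ if and only if the following two conditions hold:
\begin{itemize}
\item[\rm a)] $f^{(y)}\in W^{1,p}(\X,\mu)$ for $\nu$-a.e.\ $y$, and $f_{(x)}\in W^{1,p}(\Y,\nu)$ for $\mu$-a.e.\ $x$.
\item[\rm b)] The functions $G_\X(x,y)\coloneqq|D_\mu f^{(y)}|(x)$ and $G_\Y(x,y)\coloneqq|D_\nu f_{(x)}|(y)$ belong to $L^p(\mm)$.
\end{itemize}
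In this case, $|D_\mm f|^2=G_\X^2+G_\Y^2$ holds $\mm$-a.e.
\end{theorem}

We may assume that $\mu$ and $\nu$ have full support, and also that they are finite. Indeed, let us multiply each of them by an integrable density which is at most $1$ and is bounded away from zero on bounded sets. Up to constant factors, every test plan is a countable sum of test plans whose curves stay in a bounded set, and the latter plans are the same for the old and the new measures. So the minimal weak upper gradients do not change. We keep both assumptions for the rest of the section.

\subsection{Slices of Sobolev functions}
Under a), the function $G_\X$ has a Borel version, and so does $G_\Y$. Indeed, by Lemma \ref{lem:master} the multifunction $y\mapsto\{H:(f^{(y)},H)\in\mathscr C\}$ has closed values and Borel graph. (For $p=\infty$, we work in one ball at a time.) It thus has a sequence of $\nu$-measurable selections that is dense in each value \cite[Theorem III.30]{CV}, and their pointwise infimum is $|D_\mu f^{(y)}|$.

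For $\ppi\in\Pi_\X$, the curves $t\mapsto(\alpha_t,y)$, with $(\alpha,y)$ distributed as $\ppi\otimes\nu/\nu(\Y)$, form a test plan on $\X\times\Y$. We call these countably many plans \textbf{horizontal}, and we define \textbf{vertical} plans in the same way from $\Pi_\Y$. By Fubini's theorem and Lemma \ref{lem:master},
\begin{equation}\label{eq:hor}
\begin{gathered}
\text{if }H\in L^p(\mm)\text{ bounds }f\text{ along all horizontal plans,}\\
\text{then }H^{(y)}\text{ is a weak upper gradient of }f^{(y)}\text{ for }\nu\text{-a.e.\ }y.
\end{gathered}
\end{equation}
The following half of Theorem \ref{thm:tens} is known for $1<p<\infty$ \cite{APS,ERS2}. We include a proof that covers all exponents.

\begin{proposition}\label{prop:easy}
If $f\in W^{1,p}(\X\times\Y,\mm)$, then {\rm a)} holds and $G_\X^2+G_\Y^2\leq|D_\mm f|^2$.
\end{proposition}
\begin{proof}
Let $H\coloneqq|D_\mm f|$. By \eqref{eq:hor} and its vertical analogue, a) holds and $G_\X,G_\Y\leq H$. Fix $\ppi\in\Pi_\X$ and $\ppi'\in\Pi_\Y$. For $(\alpha,\beta)$ distributed as $\ppi\otimes\ppi'$, set $F(s,t)\coloneqq f(\alpha_s,\beta_t)$.

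Let $(a,b)\in\mathbb Q^2$. Consider the curves $\tau\mapsto(\alpha_{s+\varepsilon a\tau},\beta_{t+\varepsilon b\tau})$, where $(s,t)$ is uniform in a rational rectangle and $\varepsilon$ is so small that the parameters stay in $(0,1)^2$. They form a test plan on $\X\times\Y$. Hence, for a.e.\ $(\alpha,\beta)$, the distributional derivatives of $F$ are functions and
\[
|a\,\partial_sF+b\,\partial_tF|\leq H(\alpha_s,\beta_t)\big(a^2|\dot\alpha_s|^2+b^2|\dot\beta_t|^2\big)^{1/2},\quad\text{ for a.e.\ }(s,t).
\]
Set $k(x,\beta,t)\coloneqq|(f_{(x)}\circ\beta)'_t|/|\dot\beta_t|$, with $0/0=0$, and note that $k(x,\beta,t)\leq H(x,\beta_t)$ a.e. Optimising in $(a,b)$, we find
\[
|\partial_sF|\leq\big(H^2(\alpha_s,\beta_t)-k^2(\alpha_s,\beta,t)\big)^{1/2}|\dot\alpha_s|.
\]
This holds for every $\ppi\in\Pi_\X$. So, for $\hat\ppi'$-a.e.\ $(\beta,t)$, the function $(H^2(\cdot,\beta_t)-k^2(\cdot,\beta,t))^{1/2}$ is a weak upper gradient of $f^{(\beta_t)}$, and it dominates $G_\X(\cdot,\beta_t)$. Equivalently, $k(x,\beta,t)\leq(H^2-G_\X^2)^{1/2}(x,\beta_t)$ a.e. As $\ppi'\in\Pi_\Y$ is arbitrary, we conclude that $G_\Y\leq(H^2-G_\X^2)^{1/2}$.
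\end{proof}

\subsection{Slopes at a positive scale}
For a bounded Borel function $u$ on $\X$ or on $\Y$, and $r>0$, we define
\begin{equation}\label{eq:S}
I_ru(x)\coloneqq\essinf_{B_r(x)}u,\qquad S_ru\coloneqq\frac{u-I_ru}r,
\end{equation}
where balls are open. Note that $S_ru\geq0$ a.e. For a function on $\X\times\Y$, we write $I_r^\X$, $S_r^\X$, $S_r^\Y$ for these operators applied to its slices. The resulting functions are Borel, by Fubini's theorem. Energies built from oscillations on balls appear in the study of Minkowski contents \cite{CMP,ADG}.

The first lemma says that two slopes control the increments of a function in every direction.
\begin{lemma}\label{lem:stair}
Let $g$ be a bounded Borel function on $\X\times\Y$ and let $r,r'>0$. Then there is an $\mm$-null set $N$ such that
\[
g(x,y)-g(x',y')\leq r\,S_r^\X g(x,y)+r'S^\Y_{r'}(-g)(x',y')
\]
whenever $(x,y),(x',y')\notin N$, $\sfd_\X(x,x')<r$, and $\sfd_\Y(y,y')<r'$. The first term on the right can be omitted if $x=x'$, and the second if $y=y'$.
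\end{lemma}
\begin{proof}
The inequality is equivalent to $\essinf_{B_r(x)}g(\cdot,y)\leq\esssup_{B_{r'}(y')}g(x',\cdot)$. For non-empty open sets $U,V$ in countable bases of $\X,\Y$, set $i_U(y)\coloneqq\essinf_Ug(\cdot,y)$ and $s_V(x)\coloneqq\esssup_Vg(x,\cdot)$. Then
\begin{equation}\label{eq:minmax}
i_U(y)\leq g(x,y)\leq s_V(x),\quad\text{ for }\mm\text{-a.e.\ }(x,y)\in U\times V.
\end{equation}
Hence $\esssup_Vi_U\leq\essinf_Us_V$. So there are null sets $N_\X,N_\Y$, independent of $U$ and $V$, such that $i_U(y)\leq s_V(x')$ for all $x'\in U\setminus N_\X$ and $y\in V\setminus N_\Y$. It now suffices to choose $x'\in U\subseteq B_r(x)$ and $y\in V\subseteq B_{r'}(y')$. The last assertion follows directly from \eqref{eq:minmax}, once its exceptional sets are added to $N$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\ppi$ be a test plan on $\X\times\Y$. Let $\sigma\in L^1(\hat\ppi)$ satisfy $\inf\sigma>0$ and $\e_*(\sigma\hat\ppi)\leq C\varrho\mm$, where $\varrho\in L^1(\mm)$. Let $r_k\searrow0$, let $g_k\to f$ strongly in $L^1(\varrho\mm)$, and let $A_k\rightharpoonup A$ and $A'_k\rightharpoonup A'$ weakly in $L^1(\varrho\mm)$. Suppose that for each $k$ there is an $\mm$-null set $N$ such that, for $\ppi$-a.e.\ $\gamma$,
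\[
g_k(\gamma_t)-g_k(\gamma_{t'})\leq r_k\big(A_k(\gamma_t)+A'_k(\gamma_{t'})\big)
\]
whenever $\gamma_t,\gamma_{t'}\notin N$ and $\big|\int_t^{t'}\sigma(\gamma,\tau)\,\d\tau\big|=r_k$. Then for $\ppi$-a.e.\ $\gamma$ we have $f\circ\gamma\in W^{1,1}(0,1)$ and $|(f\circ\gamma)'_t|\leq(A+A')(\gamma_t)\,\sigma(\gamma,t)$ for a.e.\ $t$.
\end{lemma}
\begin{proof}
The map $\lambda_\gamma(t)\coloneqq\int_0^t\sigma(\gamma,\tau)\,\d\tau$ is an absolutely continuous bijection onto an interval $[0,L_\gamma]$, with Lipschitz inverse. Let $\tilde\gamma\coloneqq\gamma\circ\lambda_\gamma^{-1}$. The operator that sends $u$ to $(\gamma,s)\mapsto u(\tilde\gamma_s)$ is bounded from $L^1(\varrho\mm)$ to $L^1(\d s\,\d\ppi)$. In particular, it is weakly continuous, and $\tilde\gamma_s\notin N$ for a.e.\ $(\gamma,s)$.

Let $0\leq\theta\in C^1_c(0,\infty)$, and let $\Gamma$ be a Borel set of curves with $\inf_\Gamma L_\gamma>\max{\rm spt}(\theta)$. Apply the assumption to the points $\tilde\gamma_s$ and $\tilde\gamma_{s\pm r_k}$, multiply by $\theta(s)$, and integrate. For large $k$ we get
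\[
\int_\Gamma\!\int g_k(\tilde\gamma_s)\frac{\theta(s)-\theta(s\mp r_k)}{r_k}\,\d s\,\d\ppi\leq\int_\Gamma\!\int\big(A_k(\tilde\gamma_s)\theta(s)+A'_k(\tilde\gamma_s)\theta(s\mp r_k)\big)\,\d s\,\d\ppi.
\]
In the limit, $\pm\int_\Gamma\int f(\tilde\gamma_s)\theta'(s)\,\d s\,\d\ppi\leq\int_\Gamma\int(A+A')(\tilde\gamma_s)\theta(s)\,\d s\,\d\ppi$. Since $\Gamma$ is arbitrary and countably many $\theta$ suffice, for $\ppi$-a.e.\ $\gamma$ we have $f\circ\tilde\gamma\in W^{1,1}(0,L_\gamma)$ and $|(f\circ\tilde\gamma)'|\leq(A+A')\circ\tilde\gamma$. Composing with $\lambda_\gamma$ gives the statement.
\end{proof}

\subsection{Regularisation in one variable}
Let $\Psi\colon[0,\infty)\to[0,\infty)$ be convex and non-decreasing, with $\Psi(0)=0$, and let $r,\tau>0$. For $u\in L^\infty(\nu)$, the \textbf{resolvent} $Ju$ is the minimiser in $L^\infty(\nu)$ of
\begin{equation}\label{eq:J}
w\longmapsto{\rm E}(w)+\frac1\tau\int(w-u)^2\,\d\nu,\quad\text{ where }{\rm E}(w)\coloneqq\int\Psi\big(S_r(-w)\big)\,\d\nu.
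\end{equation}
This is well defined. Indeed, truncation at $\pm\|u\|_\infty$ does not increase either term, and $\rm E$ is convex and, by Fatou's lemma, lower semicontinuous for the $L^2$ norm on bounded subsets of $L^\infty(\nu)$. So there is a unique minimiser, and $\|Ju\|_\infty\leq\|u\|_\infty$. The next lemma follows the classical route from submodularity to contractivity \cite{CT,CG}.

\begin{lemma}\label{lem:J}
The map $J$ is order preserving. Moreover, for every convex non-decreasing $\Phi\colon[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$, we have
\begin{equation}\label{eq:contr}
\int\Phi\big((Ju-Ju')^+\big)\,\d\nu\leq\int\Phi\big((u-u')^+\big)\,\d\nu,\quad\text{ for every }u,u'\in L^\infty(\nu).
\end{equation}
\end{lemma}
\begin{proof}
Write $M_w(y)\coloneqq\esssup_{B_r(y)}w$, so that $rS_r(-w)=M_w-w$. We have $M_{w\vee w'}=M_w\vee M_{w'}$ and $M_{w\wedge w'}\leq M_w\wedge M_{w'}$. Hence neither the sum nor the maximum of $S_r(-(w\vee w'))$ and $S_r(-(w\wedge w'))$ exceeds that of $S_r(-w)$ and $S_r(-w')$. As $\Psi$ is convex and non-decreasing,
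\[
{\rm E}(w\vee w')+{\rm E}(w\wedge w')\leq{\rm E}(w)+{\rm E}(w').
\]
Let $u\leq u'$, $w=Ju$, and $w'=Ju'$. Then $(w\wedge w'-u)^2+(w\vee w'-u')^2\leq(w-u)^2+(w'-u')^2$. Adding the two inequalities, we see that $w\wedge w'$ is also a minimiser for $u$. By uniqueness, $w\leq w'$.

Since $\rm E$ is invariant under the addition of constants, $J(u+c)=Ju+c$ and $\int Ju\,\d\nu=\int u\,\d\nu$. Given any $u,u'$ and $c\geq0$, let $\bar u\coloneqq u\vee(u'+c)$. Then $J\bar u\geq Ju\vee(Ju'+c)$, whence
\[
\int(Ju-Ju'-c)^+\,\d\nu\leq\int(J\bar u-Ju'-c)\,\d\nu=\int(u-u'-c)^+\,\d\nu.
\]
Every $\Phi$ as in the statement is an integral of the functions $t\mapsto(t-c)^+$, $c\geq0$, against a non-negative measure. This gives \eqref{eq:contr}.
\end{proof}

In particular, $J$ is $1$-Lipschitz for the $L^2$ norm. Thus, for a bounded Borel function $g$ on $\X\times\Y$, the formula $(J^\Y g)_{(x)}\coloneqq J(g_{(x)})$ defines an element of $L^\infty(\mm)$. The following is the key estimate.

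\begin{proposition}\label{prop:commute}
For every $\rho>0$ we have $\int\Psi(S^\X_\rho J^\Y g)\,\d\mm\leq\int\Psi(S^\X_\rho g)\,\d\mm$.
\end{proposition}
\begin{proof}
Fix $x\in\X$ and let $u\coloneqq(I^\X_\rho g)_{(x)}$. By Fubini's theorem, for a.e.\ $x'\in B_\rho(x)$ we have $g_{(x')}\geq u$ $\nu$-a.e., and therefore $J(g_{(x')})\geq Ju$. Using Fubini's theorem again, $(I^\X_\rho J^\Y g)_{(x)}\geq Ju$. For a.e.\ $x$ it follows that
\[
\rho\,(S^\X_\rho J^\Y g)_{(x)}\leq J(g_{(x)})-Ju,\qquad\rho\,(S^\X_\rho g)_{(x)}=g_{(x)}-u.
\]
Apply \eqref{eq:contr} with $\Phi=\Psi(\cdot/\rho)$ and integrate in $x$.
\end{proof}

\subsection{Approximation of the partial gradients}
For $p=\infty$ we need a substitute for Theorem \ref{thm:energy}. The reparametrisation in its proof is of the kind used in \cite{ADS}.

\begin{lemma}\label{lem:infty}
Let $u\in W^{1,\infty}(\X,\mu)$, let $\Psi$ be as in \eqref{eq:J}, and let $\varepsilon>0$. Then there is a bounded Lipschitz function $\varphi$ with $\|\varphi-u\|_{L^1}<\varepsilon$ and $\int\Psi(\lip_a(\varphi))\,\d\mu<\int\Psi(|D_\mu u|)\,\d\mu+\varepsilon$.
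\end{lemma}
\begin{proof}
Let $\varrho\colon\X\to[0,\infty)$ be Borel and integrable. We first show that $|D_\mu u|$ bounds $u$ along every $\infty$-test plan $\ppi$ for the measure $(1+\varrho)\mu$. Reparametrise $\gamma$ by $s=\int_0^t(1+\varrho(\gamma_\tau))^{-1}\,\d\tau$, a change of variable that is absolutely continuous together with its inverse. We get curves $\tilde\gamma\colon[0,L_\gamma]\to\X$ such that the image of $\d s\,\d\ppi$ under $(\gamma,s)\mapsto\tilde\gamma_s$ is at most $C\mu$. For small $\delta>0$, the curves $t\mapsto\tilde\gamma_{s+\delta t}$, with $(\gamma,s)$ distributed as $\d s\,\d\ppi$ on $\{0<s<L_\gamma-\delta\}$, form a multiple of a $1$-test plan for $\mu$. Hence $u\circ\tilde\gamma$ is locally $W^{1,1}$, and its derivative is bounded by $|D_\mu u|(\tilde\gamma)|\dot{\tilde\gamma}|$, which is integrable. Changing variable back proves the claim.

Let $\mathcal K$ be the convex set of those $H\in L^\infty(\mu)$ such that $H\geq\lip_a(\varphi)$ for some bounded Lipschitz $\varphi$ with $\|\varphi-u\|_{L^1}<\varepsilon$. Theorem \ref{thm:energy}, with exponent $1$ and measure $(1+\varrho)\mu$, gives $\inf_{\mathcal K}\int\varrho H\,\d\mu\leq\int\varrho|D_\mu u|\,\d\mu$. The convex conjugate $\Psi^*$ is superlinear, because $\Psi$ is finite. So, for each $H\in\mathcal K$, the concave function $\varrho\mapsto\int(\varrho H-\Psi^*(\varrho))\,\d\mu$ has weakly compact superlevel sets in the positive cone of $L^1(\mu)$. Under this condition the infimum and the supremum can be exchanged (see e.g.\ \cite[Theorem 2.4]{LMS}), and we obtain
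\[
\inf_{H\in\mathcal K}\int\Psi(H)\,\d\mu=\sup_{\varrho\geq0}\inf_{H\in\mathcal K}\int\big(\varrho H-\Psi^*(\varrho)\big)\,\d\mu\leq\int\Psi(|D_\mu u|)\,\d\mu.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:rec}
Let $f$ be bounded and satisfy {\rm a)} and {\rm b)}. Let $a,b>0$ and $1\leq\varrho\in L^q(\mm)$. Then there are a convex, strictly increasing $\Psi\colon[0,\infty)\to[0,\infty)$ with $\Psi(0)=0$, scales $r_k\searrow0$, and uniformly bounded functions $u_k,w_k$ converging to $f$ in $L^1(\mm)$, such that:
\begin{itemize}
\item[\rm i)] $\limsup_k\int\Psi(S^\X_{ar_k}u_k)\,\d\mm\leq\int\Psi(G_\X)\,\d\mm<\infty$.
\item[\rm ii)] $\limsup_k\int\Psi(S^\Y_{br_k}(-w_k))\,\d\mm\leq\int\Psi(G_\Y)\,\d\mm<\infty$.
\item[\rm iii)] Each set $\{A\geq0:\int\Psi(A)\,\d\mm\leq C\}$ is relatively weakly compact in $L^1(\varrho\mm)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $|f|\leq M$. Choose a sequence $(\varphi_i)$ of Lipschitz functions $\X\to[-M,M]$ such that, for every $n$, the pairs $(\varphi_i,\lip_a(\varphi_i))$ with $\Lip(\varphi_i)\leq n$ are dense in $L^1\times L^1$ among all such pairs.

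\textsc{Case $p<\infty$.} Let $\varepsilon>0$. By Theorem \ref{thm:energy} and truncation, for a.e.\ $y$ there is a least index $i=i(y)$ with
\begin{equation}\label{eq:select}
\|\varphi_i-f^{(y)}\|_{L^1(\mu)}<\varepsilon,\qquad\big\|(\lip_a(\varphi_i)-G_\X^{(y)})^+\big\|_{L^p(\mu)}<\varepsilon.
\end{equation}
The map $y\mapsto i(y)$ is measurable. Set $u(x,y)\coloneqq\varphi_{i(y)}(x)$ if $i(y)\leq n$, and $u(x,y)\coloneqq0$ otherwise. For large $n$ we have $\|u-f\|_{L^1}\leq C\varepsilon$, where $C$ depends only on $\nu(\Y)$ and $p$. Moreover, $S_r\varphi_i(x)\leq\Lip(\varphi_i;B_r(x))$, which decreases to $\lip_a(\varphi_i)(x)$ as $r\to0$. By dominated convergence, $\limsup_{r\to0}\|(S^\X_ru-G_\X)^+\|_{L^p}\leq C\varepsilon$.

Argue in the same way for $-f$ in the other variable, take $\varepsilon=1/k$, and then choose $r_k$ small. We obtain $u_k,w_k\to f$ such that
\[
G_\X\vee S^\X_{ar_k}u_k\to G_\X,\qquad G_\Y\vee S^\Y_{br_k}(-w_k)\to G_\Y,\qquad\text{ in }L^p(\mm).
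\]
Along a subsequence, both sequences converge a.e.\ and are dominated by some $\Theta\in L^p(\mm)$. If $p>1$, let $\Psi(t)\coloneqq t^p$. If $p=1$, use the de la Vall\'ee-Poussin theorem to choose a superlinear $\Psi$ with $\Psi(\Theta)\in L^1(\mm)$. Then i) and ii) hold by dominated convergence. Item iii) follows from the Dunford--Pettis theorem, since $\varrho\in L^q(\mm)$.

\textsc{Case $p=\infty$.} Choose $n_j\nearrow\infty$ with $\int(j\varrho-n_j)^+\,\d\mm\leq2^{-j}$, and let $\Phi(t)\coloneqq\sum_j(t-n_j)^+$. This function is convex and superlinear, and $\Phi(\lambda\varrho)\in L^1(\mm)$ for all $\lambda>0$. Let $\Psi(t)\coloneqq t+\Phi^*(t)$. By Young's inequality, $\int_E\varrho A\,\d\mm\leq\lambda^{-1}\big(\int\Psi(A)\,\d\mm+\int_E\Phi(\lambda\varrho)\,\d\mm\big)$ for every Borel set $E$. This gives uniform integrability, hence iii). Now repeat the construction above, using Lemma \ref{lem:infty} to replace the second condition in \eqref{eq:select} by $\int\Psi(\lip_a(\varphi_i))\,\d\mu<\int\Psi(G_\X^{(y)})\,\d\mu+\varepsilon$. It yields $\limsup_{r\to0}\int\Psi(S_r^\X u)\,\d\mm\leq\int\Psi(G_\X)\,\d\mm+C\varepsilon$. Thus i) and ii) hold for a suitable choice of $r_k$.
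\end{proof}

\subsection{Proof of Theorem \ref{thm:tens}}
In view of Proposition \ref{prop:easy}, it remains to prove that if a) and b) hold, then $(G_\X^2+G_\Y^2)^{1/2}$ is a weak upper gradient of $f$. Truncating $f$ does not increase $G_\X$ or $G_\Y$, so by Lemma \ref{lem:master} we may assume that $f$ is bounded. Fix a test plan $\ppi$ on $\X\times\Y$ and $a,b>0$. Choose $1\leq\varrho\in L^q(\mm)$ that dominates a positive multiple of $\varrho_{\ppi'}$ whenever $\ppi'$ is $\ppi$, a horizontal plan, or a vertical plan. This is possible because there are countably many such plans. Let $\Psi,r_k,u_k,w_k$ be given by Lemma \ref{lem:rec}.

\textsc{Step 1: one sequence for both variables.} Set $\tau_k\coloneqq\|u_k-w_k\|_{L^2}+1/k$, which tends to $0$. Let $J_k$ be the resolvent \eqref{eq:J} with parameters $r=br_k$ and $\tau=\tau_k$. Define
\[
g_k\coloneqq J_k^\Y u_k,\qquad A_k\coloneqq S^\X_{ar_k}g_k,\qquad A'_k\coloneqq S^\Y_{br_k}(-g_k).
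\]
Use the slices of $w_k$ as competitors in \eqref{eq:J} and integrate in $x$. This gives
\[
\int\Psi(A'_k)\,\d\mm+\frac1{\tau_k}\|g_k-u_k\|^2_{L^2}\leq\int\Psi\big(S^\Y_{br_k}(-w_k)\big)\,\d\mm+\tau_k.
\]
Hence $g_k\to f$ in $L^2(\mm)$, and also in $L^1(\varrho\mm)$, since the $g_k$ are uniformly bounded. By Proposition \ref{prop:commute}, $\int\Psi(A_k)\,\d\mm\leq\int\Psi(S^\X_{ar_k}u_k)\,\d\mm$. Therefore, along a subsequence, $A_k\rightharpoonup A$ and $A'_k\rightharpoonup A'$ weakly in $L^1(\varrho\mm)$, and so weakly in $L^1(\mm)$. By convexity,
\begin{equation}\label{eq:AA}
\int\Psi(A)\,\d\mm\leq\int\Psi(G_\X)\,\d\mm,\qquad\int\Psi(A')\,\d\mm\leq\int\Psi(G_\Y)\,\d\mm.
\end{equation}

\textsc{Step 2: identification of the limits.} For $\varepsilon>0$ and $\gamma=(\alpha,\beta)$, set
\[
\sigma(\gamma,t)\coloneqq\varepsilon+\max\big\{|\dot\alpha_t|/a,\,|\dot\beta_t|/b\big\}.
\]
If $\big|\int_t^{t'}\sigma\big|=r_k$, then $\sfd_\X(\alpha_t,\alpha_{t'})<ar_k$ and $\sfd_\Y(\beta_t,\beta_{t'})<br_k$. Along a horizontal plan, Lemma \ref{lem:stair} allows us to apply Lemma \ref{lem:limit} to the sequences $aA_k$ and $0$. Letting $\varepsilon\to0$, we see that $A$ bounds $f$ along every horizontal plan. So does $G_\X$, and hence $A\wedge G_\X\in L^p(\mm)$. By \eqref{eq:hor} and minimality, $A\geq G_\X$. As $\Psi$ is strictly increasing, \eqref{eq:AA} forces $A=G_\X$. The vertical plans give $A'=G_\Y$ in the same way.

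\textsc{Step 3: conclusion.} By Lemma \ref{lem:stair}, we can apply Lemma \ref{lem:limit} to $\ppi$ and the sequences $aA_k$ and $bA'_k$. Thus $f\circ\gamma\in W^{1,1}(0,1)$ for $\ppi$-a.e.\ $\gamma$, and
\[
|(f\circ\gamma)'_t|\leq(aG_\X+bG_\Y)(\gamma_t)\Big(\varepsilon+\max\big\{|\dot\alpha_t|/a,\,|\dot\beta_t|/b\big\}\Big),\quad\hat\ppi\text{-a.e.}
\]
This inequality no longer involves the approximating sequence, so it holds a.e.\ for all rational $a,b,\varepsilon>0$ at once. At each such $(\gamma,t)$, let $\varepsilon\to0$, $a\searrow|\dot\alpha_t|$, and $b\searrow|\dot\beta_t|$. We obtain
\[
|(f\circ\gamma)'_t|\leq G_\X(\gamma_t)|\dot\alpha_t|+G_\Y(\gamma_t)|\dot\beta_t|\leq(G_\X^2+G_\Y^2)^{1/2}(\gamma_t)\,|\dot\gamma_t|.
\]
Since $\ppi$ is arbitrary, the proof is complete.\qed

\begin{remark}[The tensor product need not be dense]\label{rmk:tensor}
Theorem \ref{thm:tens} cannot be proven by approximating with finite sums of products. The space of Theorem \ref{thm:nondense} is bi-Lipschitz equivalent to the product of the two compact metric measure spaces given by the laws of $\kappa(z)$ and of $y(\tau)$. Let $g=\sum_{j=1}^mg_j(z)h_j(y)$, where the $g_j$ and $h_j$ are Sobolev functions on the two factors. By \eqref{eq:int}, the integral of the left-hand side of \eqref{eq:flip} against $\mathbb P_\sigma$, averaged over the words of length $n$, is at most
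\[
2\sum_{j=1}^m\big\||Dh_j|\big\|_{L^1}\int|g_j(z)-g_j(z')|\,\d\mathbb P.
\]
This tends to $0$ as $n\to\infty$, because continuous functions are dense in $L^1$. Hence Step 3 of that proof gives $\int|D_\mu(f-g)|\,\d\mu\geq\delta/4$ for these functions $g$ as well, for every $p\in[1,\infty]$.
\end{remark}

\end{document}
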